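\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{question}{Question}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}

\begin{document}
\title[Static Vacuum Metrics with Connected Horizon]{On Three-dimensional Static Vacuum Metrics with Connected Horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C25; Secondary 83C57}
\keywords{Static metric, cosmic no-hair conjecture, lens space, Einstein four-manifold.}

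\begin{abstract}
We study compact three-dimensional static vacuum metrics with positive cosmological constant and a single horizon. For every large $p$, we construct such a metric on a lens space $L(p,q)$ with one ball removed. Hence the cosmic no-hair conjecture fails in dimension three, even up to coverings, when simple connectivity is not assumed. In dimension four, we show that every two-generator finite abelian group of large order is the fundamental group of a rational homology sphere carrying a positive Einstein metric.
\end{abstract}

\maketitle

\section{Introduction}

Static vacuum spacetimes with positive cosmological constant appear in Riemannian geometry in two ways. Their time slices are the metrics at which the linearized scalar curvature fails to be surjective, and their Wick rotations are Einstein four-manifolds with a circle action. We normalize the cosmological constant to be $3$.

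\begin{definition}
A {\it static triple} $(M^3,g,V)$ is a compact connected oriented Riemannian $3$-manifold with boundary, together with a smooth function $V$, positive in the interior and zero on $\partial M$, such that
\begin{equation}\label{static}
V\Ric_g=\nabla^2V+3Vg,\qquad \Delta V=-3V.
\end{equation}
The components of $\partial M$ are called {\it horizons}.
\end{definition}

\begin{remark}\label{lift}
The system (\ref{static}) says that $G=V^2dt^2+g$ satisfies $\Ric_G=3G$. On each horizon $|\nabla V|$ is a constant $\kappa>0$. If $\kappa$ is the same on all horizons and $t$ has period $2\pi/\kappa$, then $G$ is smooth on the closed $4$-manifold obtained from $M\times \Sp^1$ by collapsing the circles over $\partial M$ (cf. \cite{am}).
\end{remark}

The classical examples are the de Sitter hemisphere, with one horizon, and the Nariai and Schwarzschild--de Sitter metrics on $\Sp^2\times[0,1]$, with two. By O. Kobayashi \cite{ko} and J. Lafontaine \cite{la}, they cover all locally conformally flat static triples. W. Boucher, G. Gibbons and G. Horowitz \cite{bgh} conjectured that de Sitter space is the only solution with a single horizon. Their cosmic no-hair conjecture is often stated for all static triples with connected boundary. One must then allow for the $\Z_2$-quotient of the Nariai metric, which leads to the following form.

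\begin{conjecture}\label{conj}
Every static triple with connected boundary is covered by one of the classical examples.
\end{conjecture}

A sharp bound for the area of a connected horizon was proved in \cite{bgh, sh}, and L. Ambrozio \cite{am} obtained an area gap and showed that the universal cover of $M$ is compact. In dimensions four to eight there are counterexamples, due to G. Gibbons, S. Hartnoll and C. Pope \cite{ghp}. New three-dimensional solutions have been constructed only recently. P. LeFloch and L. Rozoy \cite{lr} and S. McCormick \cite{mc} glued small black holes into classical solutions. T. Ozuch \cite{oz}, A. Chu and D. Stern \cite{cs}, and independently Li--Sun and Broder--Lafuente (see \cite{cs}), found torus-invariant Einstein metrics on connected sums of $\Sp^2\times \Sp^2$, and it is observed in \cite{oz} that the metrics there are static. The new triples in \cite{lr, mc, oz} have at least three horizons.

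These works also show that there are infinitely many positive Einstein $4$-manifolds, distinguished by their second Betti numbers. Since the Euler characteristic of an Einstein $4$-manifold controls the $L^2$ norm of its curvature, the next question is the following.

\begin{question}\label{q}
Are there only finitely many diffeomorphism types of closed positive Einstein $4$-manifolds with a given Euler characteristic?
\end{question}

Finiteness holds under a lower volume bound, by J. Cheeger and A. Naber \cite{cn}. For negative Einstein metrics it fails, by the Dehn fillings of M. Anderson \cite{an}.

We first show that Conjecture \ref{conj} is false.

\begin{theorem}\label{A}
For every sufficiently large integer $p$, there is a $q$ such that the lens space $L(p,q)$ with one open ball removed carries a static triple. The horizon is a strictly stable minimal sphere of area $O(p^{-2})$, and the metric is not locally conformally flat.
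\end{theorem}

Next, we turn to Einstein $4$-manifolds.

\begin{theorem}\label{B}
There is an $N_0$ such that every finite abelian group with two generators and of order $N\geq N_0$ is the fundamental group of a closed rational homology $4$-sphere admitting a metric with $\Ric_G=3G$ and volume $O(N^{-2})$.
\end{theorem}

This answers Question \ref{q} in the negative, for the least Euler characteristic possible in the oriented case.

\begin{corollary}
There are infinitely many homotopy types of closed oriented positive Einstein $4$-manifolds with Euler characteristic $2$.
\end{corollary}

Both theorems come from one construction on $\Sp^3\subset\mathbb{C}^2$, with the standard action of $\T^2=\R^2/\Z^2$.

\begin{definition}
A subgroup $\Gamma\subset\T^2$ of finite order $N$ is {\it $c$-balanced} if every nonzero vector of its preimage in $\R^2$ has length at least $cN^{-1/2}$.
\end{definition}

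\begin{theorem}\label{C}
Given $c>0$, let $\Gamma$ be a $c$-balanced group of sufficiently large order $N$. Let $M$ be $\Sp^3$ with small open balls removed around the $N$ points of a $\Gamma$-orbit on the Clifford torus. Then $M$ carries a $\Gamma$-invariant static triple, all of whose horizons are strictly stable.
\end{theorem}

\begin{remark}
(i) Our examples with one horizon are not simply connected. We do not settle the conjecture of \cite{bgh} for simply connected $M$, for which see \cite{df}.

(ii) As $N\to\infty$, the metrics converge to two solid tori with Kottler metrics, joined along a static shell of dust. The shell is made of small Schwarzschild black holes, in the spirit of the lattice universes of \cite{lw} and the doubling of the Clifford torus in \cite{ky}.

(iii) The closest earlier construction is that of \cite{kerr}, which produces Einstein metrics on $\Sp^4$ from the Kerr instanton. Kottler metrics and a doubly periodic Green function are used there as building blocks, as they are here. Gluing Schwarzschild instantons in a gauge of DeTurck type, modulo translations, is also the scheme of \cite{mc}. We do not use the results of these papers.
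\end{remark}

Section 2 contains the basic formulas and two facts about the Schwarzschild instanton, one of which is proved in the Appendix. In Section 3 we describe the limit space and show that it is infinitesimally rigid. Approximate solutions and weighted estimates are given in Section 4. The three theorems are proved in Section 5.

\section{Preliminaries}

For a metric $G$, put $E(G)=\Ric_G-3G$. We write $\delta^*\xi$ for the symmetrized covariant derivative of a $1$-form, $Bh=-\mathrm{div}\,h+\frac12d\,\mathrm{tr}\,h$ for the Bianchi operator, and $\Delta_L$ for the Lichnerowicz Laplacian. Then (cf. \cite{be})
\begin{equation}\label{basic}
BE(G)=0,\quad 2B\delta^*\xi=(\nabla^*\nabla-\Ric)\xi,\quad D\Ric(h)=\tfrac12\Delta_Lh-\delta^*Bh.
\end{equation}

A tensor is {\it static} if it is invariant under translations and reflection of $t$. Where $V>0$, a static metric can be written as
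$$G=e^{2U}dt^2+e^{-2U}\gamma,\qquad U=\log V,\quad \gamma=V^2g.$$
With $i,j$ spatial indices, we then have
\begin{align}
-e^{-4U}E_{tt}&=\Delta_\gamma U+3e^{-2U},\label{eqU}\\
E_{ij}+e^{-4U}E_{tt}\gamma_{ij}&=\Ric(\gamma)_{ij}-2\partial_iU\partial_jU-6e^{-2U}\gamma_{ij}.\label{eqg}
\end{align}
Let $h$ be a static variation of $G$, and let a dot denote the induced variation of any quantity. We put $v=\dot U$ and $k=\dot\gamma$. In spatial coordinates, with $\Gamma^l_{ij}$ the Christoffel symbols of $\gamma$, define
\begin{equation*}
K^l(h)=\big(\sqrt{\det\gamma}\,\gamma^{lj}\partial_jU\big)^{\boldsymbol{\cdot}},\qquad
J^l_{ij}(h)=\dot\Gamma^l_{ij}-\delta^l_j\dot\Gamma^n_{in}.
\end{equation*}
Thus $\partial_lK^l$ is the variation of $\sqrt{\det\gamma}\,\Delta_\gamma U$, while $\partial_lJ^l_{ij}$ is the variation of $\Ric(\gamma)_{ij}$ up to terms of the form $\Gamma*\dot\Gamma$.

On $\R^3$ we use coordinates $(s,x,y)$, the radius $r$, and the half-turn $\iota(s,x,y)=(s,-x,-y)$. The Schwarzschild instanton of mass $m$ is the complete Ricci-flat metric on $\R^2\times \Sp^2$ given by
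\begin{equation}\label{schw}
e^U=\frac{1-m/2r}{1+m/2r},\quad \gamma=\Big(1-\frac{m^2}{4r^2}\Big)^2\delta,\quad r\geq\frac m2,\quad t\in\R/8\pi m\Z.
\end{equation}
We denote it by $(X_S,G_S)$ when $m=1$. The function $\psi=(1+\frac1{4r^2})s$ is harmonic on $X_S$. Hence $\nabla^*\nabla d\psi=0$, and $\nabla^2\psi$ is trace-free and $O(r^{-2})$. Fix a nonzero radial function $\chi_0\geq0$ supported in $\{2<r<3\}$, and put $Z=\chi_0\nabla^2\psi$. Then
\begin{equation}\label{Zpos}
\int_{X_S}\langle BZ,d\psi\rangle=\int_{X_S}\langle Z,\nabla^2\psi\rangle>0.
\end{equation}
We write $\oint_R$ for the Euclidean flux through the sphere $\{r=R\}$.

\begin{lemma}\label{l21}
Let $h$ be a smooth static symmetric $2$-tensor on $X_S$ with $D\Ric(h)=0$ and $Bh=0$. Suppose $|\partial^j(h-h_*)|\leq Cr^{-1/2-j}$ for $j\leq2$ and large $r$, where $h_*$ has constant components. Then

(i) $\oint_RK(h)=4\pi(h_*)_{tt}$, and $\oint_RJ_{ij}(h)\to0$ as $R\to\infty$;

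(ii) if $h_*=0$ and $h$ is $\iota$-invariant, then $h$ is a constant multiple of $\nabla^2\psi$.
\end{lemma}

This is a linearized form of Israel's uniqueness theorem. Its proof is in the Appendix.

\begin{lemma}\label{l22}
Let $\xi$ be a static $1$-form on $X_S$ with $\nabla^*\nabla\xi=2\lambda BZ$. Suppose $|\xi|+r|\nabla\xi|\leq Cr^{-1/2}$, and $\oint_R(\nabla\xi)(\cdot,\partial_s)\to0$ as $R\to\infty$. Then $\lambda=0$ and $\xi=0$.
\end{lemma}

\begin{proof}
Apply Green's formula to $\xi$ and $d\psi$ on $\{r\leq R\}$. Since $\nabla\psi=\partial_s+O(r^{-1})$ and $\nabla^2\psi=O(r^{-2})$, the boundary terms tend to zero. So $\lambda=0$ by (\ref{Zpos}). Then $|\xi|^2$ is subharmonic and tends to zero at infinity.
\end{proof}

\section{The Structure of the Limit Space}

Put $\tau=\tan(3z/2)$ and $\tau_0=\sqrt{3/5}$, and let $\ell\in(0,\pi/3)$ be the value of $z$ at which $\tau=\tau_0$. For $0\leq z\leq\ell$ and $\phi,\theta\in\R/2\pi\Z$, consider
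\begin{gather*}
G_0=dz^2+a^2d\phi^2+b^2d\theta^2+V^2dt^2,\\
a=\frac{2\sin(3z/2)}{3\cos^{1/3}(3z/2)},\qquad V=\frac{\cos^{2/3}(3z/2)}{\cos^{2/3}(3\ell/2)},\qquad b=a(\ell)V.
\end{gather*}
It is smooth at the core $z=0$ of the solid torus, and
\begin{equation}\label{rates}
\frac{a'}a=\frac3{2\tau}+\frac\tau2,\qquad \frac{b'}b=\frac{V'}V=-\tau,\qquad \frac{(abV)'}{abV}=3\cot3z.
\end{equation}
Each of the three logarithmic derivatives $a'/a$, $b'/b$, $V'/V$ solves $f'+3f\cot3z=-3$, and their second elementary symmetric function is $-3$. Hence $E(G_0)=0$. This is a Kottler metric.

We glue two copies $\mathcal T_\pm$ of the solid torus along $\Sigma=\{z=\ell\}$, exchanging $\phi$ and $\theta$. The result is $\Sp^3$ with its standard torus action. Away from the cores we use the coordinates
$$s=\pm\int_z^\ell V\,dz,\qquad (x,y)=a(\ell)(\phi,\theta)\ \text{on }\mathcal T_+,\qquad (x,y)=a(\ell)(\theta,\phi)\ \text{on }\mathcal T_-.$$
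Fix $s_0\in(0,1)$ such that the slab $\{|s|\leq4s_0\}$ misses the cores. The half-turn $\iota$ extends to $\Sp^3$. In the slab,
$$\gamma_0=ds^2+A(s)^2dx^2+A(-s)^2dy^2,\qquad U_0=\tau_0|s|+U_1(s),$$
where $A=aV/a(\ell)$ for $s\geq0$ and $A=V^2$ for $s\leq0$. By the choice of $\tau_0$, both one-sided derivatives of $A$ at $0$ equal $-2\tau_0$. So $A$ and $U_1$ are piecewise smooth and $C^{1,1}$, with $A(0)=1$ and $U_1(0)=U_1'(0)=0$. We denote the jump of a function across $\Sigma$ by $[\,\cdot\,]$.

\begin{lemma}\label{l31}
Let $Y=f(z)\partial_z$ be smooth on one of the solid tori, and write $(\nabla^*\nabla-3)Y=F(z)\partial_z$.

(i) If $F=0$ and $f$ has a zero in $(0,\ell]$, then $Y=0$.

(ii) If $F$ does not change sign and $f(\ell)=f'(\ell)=0$, then $Y=0$.
\end{lemma}

\begin{proof}
We have $f(0)=0$ and
$$F=-f''-3f'\cot3z+\big((a'/a)^2+2\tau^2-3\big)f.$$
The last coefficient is positive, because $a'/a\geq\sqrt3$. Thus (i) follows from the maximum principle and uniqueness for ordinary differential equations, and (ii) from Hopf's lemma.
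\end{proof}

Fix a nonzero $1$-form $\eta=\eta_0(s)ds$, with $\eta_0\geq0$ supported in $(s_0,2s_0)$.

\begin{lemma}\label{l32}
Let $h$ be a static symmetric $2$-tensor invariant under $\T^2$ and $\iota$, smooth on each of $\mathcal T_\pm$, whose components are continuous across $\Sigma$. Suppose that $DE(h)=0$ and $Bh=\mu\eta$ on $\mathcal T_\pm$ for a constant $\mu$, and that
\begin{equation}\label{junction}
[\partial_sk_{xx}]=[\partial_sk_{yy}]=[\partial_sk_{xy}]=0,\qquad [K^s(h)]=4\tau_0\,v|_\Sigma.
\end{equation}
Then $h=0$.
\end{lemma}

\begin{proof}
By symmetry, the only off-diagonal component of $h$ is $h_{\phi\theta}$. On each solid torus choose $Y=f(z)\partial_z$ with $f(0)=0$ and $2f'=h_{zz}$. Then $\tilde h=h-L_YG_0$ is a variation through metrics $dz^2+H(z)$.

For such metrics, with $D=\sqrt{\det H}$, the Einstein equation gives
$$(DH^{-1}H')'=-6D\,\mathrm{Id},\qquad D''=-9D.$$
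As $\dot D(0)=0$, the variation $\dot D$ is a constant multiple of $D$. Therefore $D(H^{-1}H')^{\boldsymbol{\cdot}}$ is a constant matrix. Its diagonal entries are $D(\tilde h_{ii}/H_{ii})'$, and one off-diagonal entry is $Da^2b^{-2}(\tilde h_{\phi\theta}/a^2)'$. These vanish at the core, and so does $\tilde h_{\phi\phi}/a^2$. Hence, for constants $c_i=c_i^\pm$,
$$\tilde h_{\phi\phi}=0,\qquad \tilde h_{\theta\theta}=2c_1b^2,\qquad \tilde h_{tt}=2c_2V^2,\qquad \tilde h_{\phi\theta}=c_3a^2.$$

By (\ref{rates}), the principal curvatures of the tori $\{z=\mathrm{const}\}$ with respect to $\gamma_0$ are $V^{-1}(\frac3{2\tau}-\frac\tau2)$ along $\partial_\phi$ and $V^{-1}(-2\tau)$ along $\partial_\theta$. At $\tau_0$, the two expressions in parentheses have $\tau$-derivatives $-3$ and $-2$. The continuity of $h$ and (\ref{junction}) say that the variation of the shape operator of $\Sigma$ is the same from both sides. Since $v$ is continuous, the diagonal entries give
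$$3f_+(\ell)+2f_-(\ell)=0=2f_+(\ell)+3f_-(\ell).$$
So $f_\pm(\ell)=0$, and $L_YG_0$ does not change the geometric data on $\Sigma$.

The continuity of $h$ now gives $c_1^\pm=0$, $c_2^+=c_2^-$ and $c_3^+=c_3^-$. The function $k_{xy}=c_3A(|s|)^2$ has a corner unless $c_3=0$. Also $v|_\Sigma=c_2$ and $[K^s]=2\tau_0c_2$, so (\ref{junction}) forces $c_2=0$.

Thus $h=L_YG_0$ and $(\nabla^*\nabla-3)Y=\mu\eta$. By Lemma \ref{l31} (i), $Y=0$ on $\mathcal T_-$. The continuity of $h_{ss}$ gives $f_+'(\ell)=0$, and Lemma \ref{l31} (ii) gives $Y=0$ on $\mathcal T_+$.
\end{proof}

\section{Approximate Solutions and Weighted Estimates}

From now on $\Gamma$ is $c$-balanced of large order $N$, and constants depend on $c$ but not on $\Gamma$. The orbit of the origin lifts to a lattice $\Lambda$ in the $(x,y)$-plane, with cell area $\mathcal A=(2\pi a(\ell))^2/N$. Put
$$m=\frac{\tau_0\mathcal A}{2\pi},\qquad \varepsilon=\sqrt m,\qquad \beta=\frac1{20}.$$
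The lattices $\varepsilon^{-1}\Lambda$ lie in a compact family. In the slab, let $r$ be the Euclidean distance to $\Lambda$, and set
$$\rho=\min(r,s_0),\qquad w=\frac m\rho+\rho,$$
with $\rho=s_0$ outside the slab. On $\{r\geq m/2\}$ we have $2\varepsilon\leq w\leq3$. For the tensors in the next construction, $T=O(F)$ means that $\rho^j|\nabla^jT|\leq C_jF$ for all $j$.

Let $\mathcal G$ be the $\Lambda$-periodic function on $\R^3$ with $\Delta\mathcal G=4\pi m\sum_{p\in\Lambda}\delta_p$ and $\mathcal G-\tau_0|s|\to0$ as $|s|\to\infty$. By Fourier series and scaling, there are $c'>0$ and a constant $c_0$, with $|c_0|\leq C\varepsilon$, such that
\begin{equation}\label{green}
\begin{array}{ll}
\mathcal G=-m/r+c_0+O(r)&\text{for }r\leq c'\varepsilon,\\
\mathcal G=O(w)&\text{for }|s|\leq2\varepsilon,\\
|\partial^j(\mathcal G-\tau_0|s|)|\leq C_j\varepsilon^{1-j}e^{-c'|s|/\varepsilon}&\text{for }|s|\geq\varepsilon.
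\end{array}
\end{equation}
We modify the pair $(U_0-c_0,\gamma_0)$ in three steps.

(a) Replace $A$ and $U_1$ by their first order Taylor polynomials for $|s|\leq\varepsilon$, interpolating on $\varepsilon\leq|s|\leq2\varepsilon$.

(b) Add $\mathcal G-\tau_0|s|$ to $U$, cutting it off on $3s_0\leq|s|\leq4s_0$.

(c) Replace the resulting pair by (\ref{schw}) for $m/2\leq r\leq m^{2/3}$, interpolating on $m^{2/3}\leq r\leq2m^{2/3}$.

Let $M=\Sp^3\setminus\{r<m/2\}$, give $t$ the period $8\pi m$, and let $X$ be the closed $4$-manifold of Remark \ref{lift}. We have obtained a smooth metric $\bar G$ on $X$. It is static and invariant under $\Gamma$ and $\iota$, and {\it all tensors on $X$ below are assumed to have these symmetries}. Its curvature is $O(w\rho^{-2})$, and
\begin{equation}\label{close}
\bar G=dt^2+ds^2+dx^2+dy^2+O(w)\quad\text{in the slab, for }r\geq m.
\end{equation}

Let $\|u\|_{j,p}$ be the scale-invariant $C^{j,1/2}$ norm of $u$ on the ball about $p$ whose radius is a small fixed multiple of $\rho(p)$. We lift to the universal cover of the ball, so that the Schauder estimates are uniform. Define
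$$\|u\|_\X=\sup_p\big(|u|+\rho w^{-1/2}\|\nabla u\|_{1,p}\big),\qquad \|f\|_\Y=\sup_p\rho^2w^{-1-\beta}\|f\|_{0,p}.$$
Let $u_*$ be the tensor with constant components which equals $u$ at $(\varepsilon,0,0)$. Integrating the gradient bound and using periodicity, we get
\begin{equation}\label{osc}
|u-u_*|\leq Cw^{1/2}\|u\|_\X\quad\text{in the slab, for }r\geq m.
\end{equation}

\begin{lemma}\label{l41}
$\|E(\bar G)\|_\Y\leq Cm^{(1-\beta)/3}$.
\end{lemma}

\begin{proof}
For $r\leq m^{2/3}$ we have $E=-3\bar G$ and $\rho^2w^{-1-\beta}\leq\rho^{1-\beta}$, which suffices.

Next let $r\geq m^{2/3}$ and $|s|\leq2\varepsilon$. Here $w\leq Cm^{1/3}$, so it is enough to show $\rho^2E=O(w^2)$. On the annulus in (c), the two pairs differ by $O(m^2r^{-2}+r)=O(w^2)$. Outside it, $\Ric(\gamma)=O(1)$ and $dU=O(w/\rho)$. Moreover $\Delta_\gamma U=O(w/\rho)$, because $\mathcal G$ is harmonic and $\gamma=\delta+O(\rho)$. Now use (\ref{eqU}), (\ref{eqg}) and $\rho\leq w$.

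For $|s|\geq2\varepsilon$ we have $\gamma=\gamma_0$. The function $e=U-U_0+c_0$ is harmonic for $\delta$ where $|s|<3s_0$. By (\ref{green}), each of $c_0$, $e$, $de$ and $\Delta_\gamma e$ is $O(\varepsilon/\rho)$. Hence $E=O(\varepsilon/\rho)$, which contributes at most $C\varepsilon^{1-\beta}$ to the norm.
\end{proof}

\begin{lemma}\label{l42}
Let $G$ be a metric with $\|G-\bar G\|_\X\leq m^{1/4}$. Let $u$ be a $1$-form or a $2$-tensor with $|u|\leq1$ and $\nabla_G^*\nabla_Gu+\mathcal Ru=f$, where $\mathcal R$ is an endomorphism and
$$\|\mathcal R\|_{0,p}+\|f\|_{0,p}\leq C_1w\rho^{-2}.$$
Then $\|u\|_\X\leq C$, with $C$ depending on $C_1$.
\end{lemma}

\begin{proof}
The Schauder estimates give $\|u\|_{2,p}\leq C$. This suffices where $w$ is bounded below, so we work in the slab.

Since $m^{1/4}\leq w^{1/2}$, (\ref{close}) and (\ref{osc}) show that $\|G-G_*\|_{2,p}\leq Cw$ for $r\geq m$. Let $\Delta_*$ be the Laplacian of the constant metric $G_*$, which is nearly Euclidean. Each component of $u$ satisfies
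$$|\Delta_*u|\leq CF,\qquad F=m\rho^{-3}+\rho^{-1},\qquad r\geq m.$$
Extend $F$ by zero to $\{r<m\}$ and lift to $\R^3$.

Take a point $p$ with $|s|\leq\varepsilon$ and $\rho=\rho(p)\geq4m$. Cut $u$ off on $\{m\leq r\leq2m\}$ and on $B_{2s_0}(p)\setminus B_{s_0}(p)$. This preserves the bound for $\Delta_*u$, so
$$|\partial u|(p)\leq C\int_{B_{2s_0}(p)}F(p')\,|p-p'|^{-2}dp'.$$
A ball of radius $R\geq\varepsilon$ meets at most $CR^2/m$ cells. Therefore
$$\int_{B_R(p)}F\leq
\begin{cases}
CR^3w\rho^{-2},&R\leq\rho/2,\\
C(m\log(R/m)+R^2),&\rho/2\leq R\leq\varepsilon,\\
CR^2\log(1/m),&R\geq\varepsilon.
\end{cases}$$
Summing over dyadic radii, and using $\rho\leq C\varepsilon$, we find
$$\rho|\partial u|\leq C\Big(\frac m\rho\log\frac\rho m+\rho\log^2\frac1m\Big)\leq C\Big(\frac m\rho\Big)^{1/2}.$$
By integration, $|u-u_*|\leq Cw^{1/2}$ for $|s|\leq\varepsilon$.

For $\varepsilon\leq|s|\leq s_0$ we have $F\leq C|s|^{-1}$, while $\Delta_*|s|^{1/2}\leq-\frac18|s|^{-3/2}$. The maximum principle gives $|u-u_*|\leq C|s|^{1/2}$ there. The lemma now follows from the Schauder estimates applied to $u-u_*$.
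\end{proof}

\begin{remark}\label{limits}
Consider a sequence of $c$-balanced groups with $N\to\infty$, and tensors $u$ with $\|u\|_\X\leq C$. Along a subsequence, the constants $u_*$ converge to a limit, still called $u_*$, and $u$ has two limits in $C^2_{\rm loc}$.

(i) The {\it outer limit} $u^{\rm out}$ is defined over $\Sp^3\setminus\Sigma$, where $\bar G\to G_0$. It is $\T^2$-invariant, because the groups become dense. By (\ref{osc}), it extends continuously across $\Sigma$ with value $u_*$.

(ii) The {\it inner limit} $u^{\rm in}$ is defined on $X_S$. We dilate lengths near one horizon by $1/m$ and rescale $u$ so as to preserve its pointwise norm. Then $|\partial^j(u^{\rm in}-u_*)|\leq Cr^{-1/2-j}$ for $j\leq2$.

If both limits vanish, then (\ref{osc}) shows that $\sup|u|\to0$.
\end{remark}

The two limits are also related through fluxes.

\begin{lemma}\label{l43}
Along such a sequence, let $P$ be $\Lambda$-periodic vector fields on $\{|s|<s_0,\ r>m\}$ with $|\partial_lP^l|\leq C\rho^{-2}w^{1+\beta}$. Suppose that $P\to P^{\rm out}(s)$ for $s\neq0$ and $mP(m\,\cdot)\to P^{\rm in}$, locally uniformly. Then
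$$[(P^{\rm out})^s]=\frac{\tau_0}{2\pi}\lim_{R\to\infty}\oint_RP^{\rm in}.$$
\end{lemma}

\begin{proof}
Apply the divergence theorem on $\{|s|<d,\ r>Rm\}/\Lambda$. The integral of $\rho^{-2}w^{1+\beta}$ over this set is at most $Cm(R^{-\beta}+d^\beta)$. Divide by $\mathcal A=2\pi m/\tau_0$ and let $N\to\infty$. Then let $d\to0$ and $R\to\infty$.
\end{proof}

\section{The Construction of Static Triples and Einstein Metrics}

For a symmetric $2$-tensor $h$ on $X$, put
$$\xi(h)=B_{\bar G}h-\mu(h)\eta,$$
where the number $\mu(h)$ is chosen so that
\begin{equation}\label{orth}
\int_{\Sp^3}\langle\xi(h),\eta\rangle=0
\end{equation}
with respect to $\gamma_0$. Integration by parts gives $|\mu(h)|\leq C\sup|h|$.

Let $Z_m$ consist of a copy of $Z$ near each horizon, scaled to have pointwise norm $m^{-2}|Z|$. Let $\X_0$ be the space of tensors $h$ of class $C^{2,1/2}$ that are $L^2$-orthogonal to $Z_m$. We shall solve
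\begin{equation}\label{main}
E(G)+\delta_G^*\xi(h)=\lambda Z_m,\qquad G=\bar G+h,\quad (h,\lambda)\in\X_0\times\R.
\end{equation}
The term $\lambda Z_m$ accounts for translations of the black holes normal to $\Sigma$. Condition (\ref{orth}) will force it to vanish. By (\ref{basic}), the linearization of (\ref{main}) is
$$\mathcal L(h,\lambda)=DE(h)+\delta^*\xi(h)-\lambda Z_m=\tfrac12\Delta_Lh-3h-\mu(h)\delta^*\eta-\lambda Z_m.$$

\begin{lemma}\label{l51}
For large $N$, the operator $\mathcal L:\X_0\times\R\to\Y$ is invertible, and
$$\|h\|_\X+|\lambda|\leq C\|\mathcal L(h,\lambda)\|_\Y.$$
\end{lemma}

\begin{proof}
Since $\Delta_L$ is self-adjoint and elliptic, $\mathcal L$ has index zero. By Lemma \ref{l42}, it is enough to bound $\sup|h|+|\lambda|$. If this is impossible, there is a sequence with $N\to\infty$,
$$\sup|h|+|\lambda|=1,\qquad \|\mathcal L(h,\lambda)\|_\Y\to0.$$
By Lemma \ref{l42}, $\|h\|_\X\leq C$. We pass to limits as in Remark \ref{limits}, and assume that $\lambda$ and $\mu(h)$ converge.

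\smallskip
\underline{Step 1}. The inner limit.

Put $\xi^{\rm in}=Bh^{\rm in}$. Then $D\Ric(h^{\rm in})+\delta^*\xi^{\rm in}=\lambda Z$, and so $\nabla^*\nabla\xi^{\rm in}=2\lambda BZ$ by (\ref{basic}). As $|\xi^{\rm in}|+r|\nabla\xi^{\rm in}|\leq Cr^{-3/2}$, Lemma \ref{l22} shows that $\lambda\to0$ and $\xi^{\rm in}=0$. Hence Lemma \ref{l21} applies to $h^{\rm in}$.

\smallskip
\underline{Step 2}. The jump conditions.

The outer limit satisfies $DE(h^{\rm out})+\delta^*\xi^{\rm out}=0$, where $\xi^{\rm out}=Bh^{\rm out}-\mu\eta$. On either side of $\Sigma$ this is a regular linear system of ordinary differential equations, so $h^{\rm out}$ is smooth up to $\Sigma$.

Along the sequence, for $|s|<s_0$ and $r>m$, we have
$$|\partial\bar G|\leq Cw/\rho,\qquad |\partial h|+|\xi|\leq Cw^{1/2}/\rho.$$
Also $E(\bar G)$ and $DE(h)+\delta^*\xi$ are bounded in $\Y$. We linearize (\ref{eqU}) and (\ref{eqg}). Products of $\partial\bar G$ with $\partial\bar G$, $\partial h$ or $\xi$ are bounded by $C\rho^{-2}w^{3/2}$. The same bound holds for $(\delta^*\xi)_{tt}$ and for the terms without derivatives. It follows that the vector fields
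$$K^l(h),\qquad J^l_{ij}(h)+\tfrac12(\delta^l_i\xi_j+\delta^l_j\xi_i)$$
satisfy the hypotheses of Lemma \ref{l43}. Their inner fluxes are given by Lemma \ref{l21} (i). Since $(h_*)_{tt}=2v|_\Sigma$, the outer limit satisfies
$$[K^s]=4\tau_0\,v|_\Sigma,\qquad [\dot\Gamma^s_{ij}]=0\ \ (i,j\in\{x,y\}),\qquad [\xi_s-\dot\Gamma^x_{sx}-\dot\Gamma^y_{sy}]=0.$$
As $\gamma_0$ is $C^1$ and $k$ is continuous, these amount to (\ref{junction}) and $[\xi_s]=0$.

\smallskip
\underline{Step 3}. Both limits vanish.

By symmetry $\xi^{\rm out}=\xi_sds$, and $(\nabla^*\nabla-3)\xi^{\rm out}=0$ by (\ref{basic}). Condition (\ref{orth}) gives a zero of $\xi_s$ in the support of $\eta$. So $\xi^{\rm out}=0$ on $\mathcal T_+$ by Lemma \ref{l31} (i). Since $[\xi_s]=0$, the same lemma gives $\xi^{\rm out}=0$ on $\mathcal T_-$.

Lemma \ref{l32} now yields $h^{\rm out}=0$, and hence $h_*=0$. By Lemma \ref{l21} (ii), $h^{\rm in}$ is a multiple of $\nabla^2\psi$. It is orthogonal to $Z$, so it vanishes by (\ref{Zpos}). Thus $\sup|h|+|\lambda|\to0$, a contradiction.
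\end{proof}

\textbf{The Proof of Theorem \ref{C}:}

\begin{proof}
Write (\ref{main}) as $E(\bar G)+\mathcal L(h,\lambda)+Q(h)=0$. The remainder $Q(h)$ is a sum of terms
$$h*\nabla^2h,\qquad \nabla h*\nabla h,\qquad \mathrm{Rm}*h*h,\qquad \mu(h)\nabla h*\eta,$$
with coefficients that are smooth functions of $h$. Each term carries a factor $\rho^{-2}w^{1/2}$, and $w\geq m^{1/2}$. Hence, for $h$ and $h'$ small in $\X$,
$$\|Q(h)-Q(h')\|_\Y\leq Cm^{-1/4-\beta/2}(\|h\|_\X+\|h'\|_\X)\|h-h'\|_\X.$$
Note that $\frac{1-\beta}3-\frac14-\frac\beta2=\frac1{24}>0$. By Lemmas \ref{l41} and \ref{l51}, the contraction principle gives a solution of (\ref{main}) with
\begin{equation}\label{size}
\|h\|_\X+|\lambda|\leq Cm^{(1-\beta)/3}.
\end{equation}
It is smooth by elliptic regularity. The same count of weights gives $\|E(G)\|_\Y\leq Cm^{1/24}$.

\smallskip
{\bf Claim}: For large $N$, we have $\xi=\xi(h)=0$ and $\lambda=0$.
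\smallskip

Applying $B_G$ to (\ref{main}), we get
\begin{equation}\label{vec}
(\nabla_G^*\nabla_G-\Ric_G)\xi=2\lambda B_GZ_m.
\end{equation}
Suppose the claim fails along a sequence with $N\to\infty$. For fixed $G$, the equations (\ref{vec}) and (\ref{orth}) are linear in $(\xi,\lambda)$. So we may rescale this pair to have $\sup|\xi|+|\lambda|/m=1$. Lemma \ref{l42} applies by (\ref{size}), and we pass to limits with $\lambda/m\to\hat\lambda$.

The outer limit is continuous, satisfies (\ref{orth}), and solves $(\nabla^*\nabla-3)\xi^{\rm out}=0$ on $\mathcal T_\pm$. As in Step 3 above, $\xi^{\rm out}=0$. Therefore $\xi_*=0$, and
$$\nabla^*\nabla\xi^{\rm in}=2\hat\lambda BZ,\qquad |\xi^{\rm in}|+r|\nabla\xi^{\rm in}|\leq Cr^{-1/2}.$$
Consider $P^l=\sqrt{\det G}\,G^{lj}\nabla_j\xi_s$. By (\ref{vec}),
$$|\partial_lP^l|\leq C\big(|\partial G||\nabla\xi|+|\Ric_G|+|\lambda B_GZ_m|\big)\leq C\rho^{-2}w^{1+\beta}.$$
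Since $P^{\rm out}=0$, Lemma \ref{l43} supplies the flux condition of Lemma \ref{l22}. Hence $\hat\lambda=0$ and $\xi^{\rm in}=0$. This contradicts the normalization and proves the claim.

Thus $\Ric_G=3G$. As $G$ is static, it has the form $V^2dt^2+g$, and $(M,g,V)$ is a $\Gamma$-invariant static triple. By (\ref{size}), the metrics $m^{-2}G$ converge to $G_S$ in $C^2$ near each horizon. So the horizons, which are totally geodesic, have area $(16\pi+o(1))m^2$, and $\Ric_g(\nu,\nu)<0$ for their unit normal $\nu$. Hence they are strictly stable.
\end{proof}

It remains to find suitable groups.

\begin{lemma}\label{l52}
Let $d,p,q$ be positive integers with $\sqrt p/2\leq q\leq\sqrt p$, and put
$$\Gamma=\tfrac1d\big(\Z^2+\Z(\tfrac1p,\tfrac qp)\big)\big/\Z^2.$$
Then $\Gamma\cong\Z_d\times\Z_{dp}$, and $\Gamma$ is $\frac14$-balanced.
\end{lemma}

\begin{proof}
The preimage of $\Gamma$ has the basis $\frac1{dp}(1,q)$, $\frac1d(0,1)$, which gives the isomorphism. Its elements are $\frac1{dp}(i,j)$ with $j\equiv qi$ mod $p$. If $|i|,|j|<q/2$, then $|j-qi|<p$. So $j=qi$, and $i=j=0$. Thus nonzero vectors have length at least $q/(2dp)\geq\frac14(d^2p)^{-1/2}$.
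\end{proof}

\textbf{The Proof of Theorem \ref{A}:}

\begin{proof}
Let $\omega$ be the number of prime divisors of $p$, so that $2^\omega=p^{o(1)}$. By inclusion-exclusion, the interval $[\sqrt p/2,\sqrt p]$ contains at least $2^{-\omega-1}\sqrt p-2^\omega$ integers prime to $p$. For large $p$ we may choose one of them as $q$.

The group of Lemma \ref{l52} with $d=1$ acts freely on $\Sp^3$, with quotient $L(p,q)$. It permutes the horizons in Theorem \ref{C} simply transitively. Hence $M/\Gamma$ is a static triple with one strictly stable horizon, of area $O(m^2)=O(p^{-2})$. Its universal cover $M$ has $p>2$ horizons, so it is none of the classical examples. By \cite{ko, la}, it is not locally conformally flat.
\end{proof}

\textbf{The Proof of Theorem \ref{B}:}

\begin{proof}
Write the group as $\Z_d\times\Z_{dp}$, and realize it by Lemma \ref{l52} with $q=\lfloor\sqrt p\rfloor$. If $N=d^2p$ is large, the proof of Theorem \ref{C} gives an Einstein metric $G$ on $X$. By van Kampen's theorem, $X$ is simply connected. The circle action on $X$ fixes exactly $N$ two-spheres, so $\chi(X)=2N$.

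Let $(\alpha_1,\alpha_2)\in\Gamma$ act on $X$ by its action on $M$ together with
$$t\mapsto t+8\pi m(\alpha_1+\alpha_2).$$
This action is isometric and preserves the orientation. Suppose a nontrivial element fixes a point of $M$. Then this point lies on a core circle, and exactly one of $\alpha_1,\alpha_2$ is zero. Over such a point the $t$-circle is not collapsed, and it is rotated nontrivially. So the action on $X$ is free.

The quotient $X/\Gamma$ is oriented and Einstein, with fundamental group $\Gamma$ and Euler characteristic $2$. Its Betti numbers $b_1$ and $b_3$ vanish, and hence so does $b_2$. Its volume is at most $Cm/N\leq CN^{-2}$.
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{l21}. The function $F$ below and its divergence identity go back to the uniqueness proofs of W. Israel \cite{is} and D. Robinson \cite{ro}.

\begin{lemma}\label{l61}
Under the hypotheses of Lemma \ref{l21}, $h=(h_*)_{tt}G_S+L_YG_S$ for a smooth static vector field $Y$.
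\end{lemma}

\begin{proof}
After subtracting a multiple of $G_S$, we may assume $(h_*)_{tt}=0$. Then $|v|+r|\partial v|\leq Cr^{-1/2}$.

For a static metric with $0<V<1$ and $dV\neq0$, put
$$W=|dU|_\gamma,\qquad S=\sinh|U|,\qquad F=\frac{\sqrt W}S=\frac{2|dV|_g^{1/2}}{1-V^2}.$$
The Ricci-flat equations are $\Delta_\gamma U=0$ and $\Ric(\gamma)=2dU\otimes dU$. Modulo these equations and their derivatives, Bochner's formula gives
$$\mathrm{div}_\gamma(S^2\nabla F)=S\sqrt W\big(\tfrac14|\nabla^\top\log W|^2+\tfrac12|\sigma|^2\big).$$
Here $\nabla^\top$ is the gradient along the level sets of $U$, and $\sigma$ is their trace-free second fundamental form.

For $G_S$ we have $F=1$, $\nabla^\top W=0$ and $\sigma=0$. Hence $\mathrm{div}_\gamma(S^2\nabla\dot F)=0$. On the horizon $\dot F=0$, since $|dV|_g$ is determined there by the period of $t$. At infinity $\dot F=O(r^{1/2})$. The function $\coth|U|\geq1$ solves the same equation and grows like $r$. By the maximum principle, $|\dot F|$ is less than every positive multiple of $\coth|U|$. So $\dot F=0$.

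Write the spatial Schwarzschild metric as $d\zeta^2+R(\zeta)^2g_{\Sp^2}$, where $\zeta$ is the distance to the horizon. Define $Y=Y^\zeta\partial_\zeta+Y^\top$ by $Y^\zeta=\dot V/V'$ and
\begin{equation}\label{mixed}
R^2\partial_\zeta Y^\top+\nabla^{\Sp^2}Y^\zeta=h(\partial_\zeta,\cdot)^\top,\qquad Y^\top|_{\zeta=0}=0,
\end{equation}
with indices raised by $g_{\Sp^2}$. As $Y^\zeta$ is odd and $Y^\top$ is even in $\zeta$, the field $Y$ is smooth on $X_S$. The variation $h-L_YG_S$ has $\dot V=0$ and no mixed components. Since $\dot F=0$, it has no $\zeta\zeta$ component either. So it changes only the metrics on the level spheres.

The equation $\Delta_gV=0$ shows that their mean curvature is unchanged. The Codazzi equation then shows that $\dot\sigma$ is divergence-free, so $\dot\sigma=0$ on $\Sp^2$. Thus $h-L_YG_S=R^2k_0$ with $k_0$ independent of $\zeta$. Since $g$ is scalar-flat, the Gauss equation shows that $k_0$ preserves the Gaussian curvature of $\Sp^2$ to first order. Therefore $k_0$ is a Lie derivative of $g_{\Sp^2}$, and we add the corresponding vector field to $Y$.
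\end{proof}

\textbf{The Proof of Lemma \ref{l21}:}

\begin{proof}
(i) For $h=G_S$ we have $\dot\Gamma=0$ and $\oint_RK=4\pi$. By Lemma \ref{l61}, it remains to treat $h=L_YG_S$. The flux of $K$ is then zero, being the integral of the Lie derivative of the closed form $*_\gamma dU$.

The equation $2\partial_\zeta Y^\zeta=h_{\zeta\zeta}$ and (\ref{mixed}) give $|Y|\leq Cr\log r$. As $Bh=0$, we have $\nabla^*\nabla Y=0$, so $|\partial^jY|\leq Cr^{1-j}\log r$. Since $\gamma=\delta+O(r^{-2})$,
$$J^l_{ij}=\partial_i\partial_jY^l-\delta^l_j\,\partial_i\partial_nY^n+O(r^{-3}\log r).$$
The leading part is divergence-free for any smooth extension of $Y$ to $\R^3$, so its flux is zero.

(ii) If $h_*=0$, the same two equations show that $Y^\zeta=O(r^{1/2})$, and that $Y^\top$ converges in $C^1(\Sp^2)$ at the rate $r^{-1/2}$. The limit is a Killing field of $\Sp^2$, because $h\to0$. After subtracting it and averaging over $\iota$, we may assume that $|Y|\leq Cr^{1/2}$ and that $Y$ is $\iota$-invariant.

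From $\nabla^*\nabla Y=0$, the Euclidean Laplacian of each component of $Y$ is $O(r^{-5/2})$. Hence $Y$ tends to a constant vector at infinity, and by symmetry this vector is $c_4\partial_s$ for some $c_4$. The function $|Y-c_4\nabla\psi|^2$ is subharmonic and tends to zero. Therefore $Y=c_4\nabla\psi$ and $h=2c_4\nabla^2\psi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{am} L. Ambrozio, {\it On static three-manifolds with positive scalar curvature}, J. Differential Geom. 107 (2017), 1--45.

\bibitem{an} M. T. Anderson, {\it Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006), 219--261.

\bibitem{be} A. L. Besse, {\it Einstein Manifolds}, Springer, 1987.

\bibitem{bgh} W. Boucher, G. W. Gibbons and G. T. Horowitz, {\it Uniqueness theorem for anti-de Sitter spacetime}, Phys. Rev. D 30 (1984), 2447--2451.

\bibitem{cn} J. Cheeger and A. Naber, {\it Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015), 1093--1165.

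\bibitem{cs} A. C.-P. Chu and D. Stern, {\it A variational construction for Einstein metrics on connected sums of $S^2\times S^2$}, arXiv:2610.29882.

\bibitem{df} R. R. de Farias, {\it Area-minimizing surfaces and the rigidity of three-dimensional electrostatic systems}, arXiv:2611.32478.

\bibitem{kerr} {\it Einstein metrics on the four-sphere from Kerr}, preprint, arXiv:2612.45232.

\bibitem{ghp} G. W. Gibbons, S. A. Hartnoll and C. N. Pope, {\it Bohm and Einstein-Sasaki metrics, black holes, and cosmological event horizons}, Phys. Rev. D 67 (2003), 084024.

\bibitem{is} W. Israel, {\it Event horizons in static vacuum space-times}, Phys. Rev. 164 (1967), 1776--1779.

\bibitem{ky} N. Kapouleas and S.-D. Yang, {\it Minimal surfaces in the three-sphere by doubling the Clifford torus}, Amer. J. Math. 132 (2010), 257--295.

\bibitem{ko} O. Kobayashi, {\it A differential equation arising from scalar curvature function}, J. Math. Soc. Japan 34 (1982), 665--675.

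\bibitem{la} J. Lafontaine, {\it Sur la g\'eom\'etrie d'une g\'en\'eralisation de l'\'equation diff\'erentielle d'Obata}, J. Math. Pures Appl. 62 (1983), 63--72.

\bibitem{lr} P. G. LeFloch and L. Rozoy, {\it Existence of static axisymmetric solutions to the Einstein equations}, arXiv:2610.34555.

\bibitem{lw} R. W. Lindquist and J. A. Wheeler, {\it Dynamics of a lattice universe by the Schwarzschild-cell method}, Rev. Mod. Phys. 29 (1957), 432--443.

\bibitem{mc} S. McCormick, {\it Static systems with many black holes and positive cosmological constant}, arXiv:2612.13691.

\bibitem{oz} T. Ozuch, {\it Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem{ro} D. C. Robinson, {\it A simple proof of the generalization of Israel's theorem}, Gen. Relativity Gravitation 8 (1977), 695--698.

\bibitem{sh} Y. Shen, {\it A note on Fischer-Marsden's conjecture}, Proc. Amer. Math. Soc. 125 (1997), 901--905.

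\end{thebibliography}

\end{document}
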